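\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,float}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[hidelinks]{hyperref}
\SetAlgorithmName{Construction}{Construction}{List of Constructions}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\enc}{\operatorname{enc}}

\title{Subset Distance Preservers Are Superquadratic up to $n^{1-o(1)}$ Terminals in Unweighted Undirected Graphs:\\ Lower Bounds and Trade-offs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $c\in(0,1)$, there are $n$-vertex undirected unweighted graphs with $\sigma=\lfloor n^{1-c}\rfloor$ terminals in which every subgraph that preserves the distances between the terminals has at least $\sigma^{2+c^3/270}$ edges. Coppersmith and Elkin [SODA'05 and SIDMA'06] showed that $\omega(\sigma^2)$ edges may be needed when $\sigma=o(n^{9/16})$. Bodwin [SODA'17 and SICOMP'21] extended the range to $\sigma\le n^{2/3-o(1)}$. He asked whether $O(\sigma^2)$ edges always suffice for $\sigma=\Omega(n^{1-c})$ and some constant $c>0$, and called this the main open question on distance preservers. Our result answers it in the negative, in the most restricted of its settings.

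The lower bound remains $\omega(\sigma^2)$ up to $\sigma=n/2^{O((\log n)^{4/5})}$. It also applies to subset spanners with additive error $+1$, and to subset reachability preservers of directed acyclic graphs.

For undirected weighted graphs, we give a lower bound of $\Omega(n^{2/3}\sigma^{4/3})$, which improves Bodwin's $\Omega(n^{2/3}\sigma)$. In that setting, $O(\sigma^2)$ edges always suffice if and only if $\sigma=\Omega(n)$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

This paper concerns the size of a \textbf{S}ubset \textbf{D}istance \textbf{P}reserver (\emph{SDP}). Given an $n$-vertex graph $G=(V,E)$ and a set $S\subseteq V$ of $\sigma$ \emph{terminals}, an SDP is a subgraph in which any two terminals are at the same distance as in $G$. The notion is due to Coppersmith and Elkin \cite{CE06}. A shortest path tree from each terminal gives an SDP with $O(n\sigma)$ edges. On the other side, a clique on the terminals shows that $\Omega(\sigma^2)$ edges may be needed.

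Let $U(n,\sigma)$ be the worst-case size of a smallest SDP over undirected unweighted graphs, and let $W(n,\sigma)$ be the same quantity for undirected graphs with positive weights. The two trivial bounds meet at $\sigma=\Theta(n)$. It is natural to ask how far $\sigma$ can drop while a constant number of edges per pair of terminals still suffices.

\begin{question}[{\cite[Open Question 3]{Bod21}}]\label{que:main}
Is there a constant $c>0$ such that, whenever $\sigma=\Omega(n^{1-c})$, an SDP with $O(\sigma^2)$ edges exists?
\end{question}

Bodwin \cite{Bod21} described this as ``the main open question in the area of distance preservers''. He noted that a positive answer was not known even for undirected unweighted graphs, and that a negative one was not known even for directed weighted graphs.

Several facts point towards a positive answer for unweighted graphs. There, $O(\sigma^2)$ edges do suffice for some $\sigma=o(n)$ \cite{Bod21}. If an additive error of $+2$ is allowed, then $O(n\sqrt\sigma)$ edges suffice \cite{Pet09,CGK13}, which is $O(\sigma^2)$ for all $\sigma\ge n^{2/3}$. The known superquadratic lower bounds also stop at $n^{2/3}$ terminals (see Table~\ref{tab:known}).

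\begin{table}[t]
\centering\small\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Graphs} & \textbf{Lower bound} & \textbf{Range} & \textbf{Reference}\\
\hline\hline
Unweighted & $\sigma^{2+c^3/270}$ & $\sigma\le n^{1-c}$ & Theorem~\ref{thm:main}\\
\hline
Unweighted & $\sigma^2\cdot 2^{4(\log\sigma)^{2/5}}$ & $\sigma\le n/2^{11(\log n)^{4/5}}$ & Claim~\ref{clm:threshold}\\
\hline
Unweighted & $\sigma^{2+1/84-o(1)}$ & $\sigma=n^{2/3}$ & Claim~\ref{clm:framework}\\
\hline
Weighted & $\Omega(n^{2/3}\sigma^{4/3})$ & $\sigma\le n$ & Theorem~\ref{thm:weighted}\\
\hline
\end{tabular}
\caption{Our lower bounds on the size of an SDP in undirected graphs, for sufficiently large $\sigma$.}\label{tab:ours}
\end{table}

We answer Question~\ref{que:main} in the negative. For every $c\in(0,1)$ and all sufficiently large $\sigma\le n^{1-c}$, we show that
\[
U(n,\sigma)\ \ge\ \sigma^{2+c^3/270}.
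\]
Our graphs are undirected and unweighted, so the answer is negative for weighted graphs and for directed graphs as well. Table~\ref{tab:ours} lists our results.

Our proof resembles an accounting scheme from approximate shortest paths. Roditty and Sapir \cite{RS25} analyze their $+2\sum_{i=1}^{k+1}W_i$ approximation by moving through a hierarchy of pivots one level at a time. They charge the error of each step to a \emph{distinct} edge, so that nothing is charged twice. We use a similar scheme to force an error to be zero. Each hard pair of terminals receives a pivot on each of $k+1$ levels, and the error that a path makes on a level is charged to a \emph{distinct} coordinate. A loss on one level therefore cannot be cancelled on another, and the levels can be settled one after the other. We use no theorem of \cite{RS25}.

\begin{table}[t]
\centering\small\renewcommand{\arraystretch}{1.5}
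\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Graphs} & \textbf{Bound} & \textbf{Range} & \textbf{Reference}\\
\hline\hline
Unweighted & $\omega(\sigma^2)$ & $\sigma=o(n^{9/16})$ & \cite{CE06}\\
\hline
Unweighted & $\omega(\sigma^2)$ & $\sigma\le n^{2/3}/2^{\Theta(\sqrt{\log n})}$ & \cite{Bod21}\\
\hline
Weighted & $\omega(\sigma^2)$ & $\sigma=o(n^{3/5})$ & \cite{CE06}\\
\hline
Weighted & $\Omega(n^{2/3}\sigma)$ & $\sigma=O(n^{2/3})$ & \cite{Bod21}\\
\hline\hline
Unweighted & $O(n^{2/3}\sigma^{4/3})$ & $\sigma\ge\sqrt n$ & \cite{BV21}\\
\hline
Unweighted & $O(\sigma^2)$ & $\sigma\ge n/\sqrt{\mathrm{RS}(n)}$ & \cite{Bod21}\\
\hline
\end{tabular}
\caption{Earlier lower and upper bounds for undirected graphs. $\mathrm{RS}(n)$ is the Ruzsa--Szemer\'edi function, which is unbounded and at most $2^{O(\sqrt{\log n})}$.}\label{tab:known}
\end{table}

Since no polynomial gap between $\sigma$ and $n$ is possible, a finer question arises.

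\begin{question}\label{que:threshold}
How large can $n/\sigma$ be if $O(\sigma^2)$ edges are always to suffice?
\end{question}

For weighted graphs we settle Question~\ref{que:threshold}. We prove that $W(n,\sigma)=\Omega(\sigma^2(n/\sigma)^{2/3})$, so the ratio must be bounded. For unweighted graphs the ratio may be unbounded \cite{Bod21}, and our answer is partial: it is at most $2^{O((\log n)^{4/5})}$.

\subsection{Related Work}\label{sec:related}

An SDP is a special case of a \emph{pairwise} preserver, which keeps the distances of $p$ arbitrary pairs. Coppersmith and Elkin \cite{CE06} proved that $O(\min\{n+\sqrt n\,p,\ n\sqrt p\})$ edges suffice in undirected graphs. For unweighted graphs, Bodwin and Vassilevska Williams \cite{BV21} obtained $O(n^{2/3}p^{2/3}+np^{1/3})$. Recently, Chen, Chen, Tan and Yang \cite{CCTY26} obtained $O(n^{8/9}p^{4/9})$ for $\sqrt n\le p\le n$. Simonov, Soheil and Verma \cite{SSV26} studied the complexity of finding a smallest preserver of a given instance.

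Coppersmith and Elkin also proved pairwise lower bounds. These are $\Omega(n^{2/3}p^{2/3})$ for weighted graphs, and $\Omega(n^{2d/(d^2+1)}p^{d(d-1)/(d^2+1)})$ for unweighted graphs and any integer $d\ge2$. They show that $\omega(p)$ edges may be needed up to $p=n^{2-o(1)}$. They do not address Question~\ref{que:main}, because the hard pairs are only a small fraction of all pairs of their endpoints.

The closest earlier work is Bodwin's lower bound \cite{Bod21}. He starts from a three-layered graph that is built on Behrend's sphere \cite{Beh46}, in the manner of Ruzsa and Szemer\'edi \cite{RS78}. Using the obstacle product of Abboud and Bodwin \cite{AB17}, he then replaces each middle vertex by a graph with long unique paths. Those paths are straight lines whose directions are in convex position, an idea used by Alon \cite{Alo02}, Hesse \cite{Hes03}, and Coppersmith and Elkin \cite{CE06}. Variants of these line systems also underlie lower bounds for sourcewise reachability preservers \cite{AB24} and for additive spanners \cite{BHVWX24}.

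We use both of Bodwin's ingredients, the sphere and the convex directions. Our contribution is to chain them through many levels, so that each one supplies the hypothesis that the other needs.

\section{Toolkit}\label{sec:toolkit}

\subsection{Basic graph notions}

Graphs are undirected unless we say otherwise, and $\delta_G(u,v)$ is the distance between $u$ and $v$ in $G$. For a positive integer $q$, let $[q]_0=\{0,1,\ldots,q-1\}$. We write $\ip{\cdot}{\cdot}$ and $\norm{\cdot}$ for the Euclidean inner product and norm. Logarithms are to base $2$, and always $2\le\sigma\le n$.

Adding isolated vertices, or declaring more vertices to be terminals, cannot decrease the size of a smallest SDP. To bound $U(n,\sigma)$ or $W(n,\sigma)$ from below, it is thus enough to give a graph with \emph{at most} $n$ vertices and \emph{at most} $\sigma$ terminals.

\subsection{Layered graphs}

A \emph{layered graph} is an unweighted graph whose vertices are partitioned into layers $X,V_0,\ldots,V_L,Y$, in this order, such that every edge joins two consecutive layers. Its terminals are $X\cup Y$. An edge is \emph{inner} if it is not incident to a terminal. A path from $X$ to $Y$ is \emph{forward} if it has exactly one vertex in each layer. Such a path has $L$ inner edges.

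Let $P\subseteq X\times Y$ be a set of \emph{demands}. The graph is \emph{rigid} for $P$ if:
\begin{itemize}
\item every $(s,t)\in P$ is joined by exactly one forward path, and
\item no inner edge lies on the forward paths of two different demands.
\end{itemize}

\begin{observation}\label{obv:rigid}
Let $G$ be rigid for $P$, and let $H$ be a subgraph with $\delta_H(s,t)\le\delta_G(s,t)+1$ for all $(s,t)\in P$. Then $H$ has at least $L|P|$ edges.
\end{observation}

\begin{proof}
A path from $X$ to $Y$ that steps back to the previous layer $b$ times has length $L+2+2b$. Hence $H$ contains the forward path of every demand.
\end{proof}

\begin{observation}\label{obv:restrict}
Let $G$ be rigid for $P$, where $|P|\ge\rho|X||Y|$, and let $\mu\le\min\{|X|,|Y|\}$ be a positive integer. We can delete all but $\mu$ vertices from each of $X$ and $Y$ so that the remaining graph is rigid for at least $\rho\mu^2$ demands.
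\end{observation}

\begin{proof}
Keep independent uniformly random $\mu$-subsets of $X$ and $Y$. In expectation, at least $\rho\mu^2$ demands keep both endpoints. Their forward paths survive, and no new path is created.
\end{proof}

\subsection{Fractions and spheres}

For an integer $C\ge1$, let $0=\tau_0<\tau_1<\cdots<\tau_L=1$ be the rationals in $[0,1]$ with denominator at most $C$. This is the \emph{Farey sequence} of order $C$.

\begin{observation}\label{obv:farey}
$C^2/4\le L\le C^2$.
\end{observation}

\begin{proof}
$L$ is the number of coprime pairs $(u,v)$ with $1\le u\le v\le C$. The sum of the reciprocal squares of the primes is less than $1/2$. Hence at least $C^2/2$ pairs in $\{1,\ldots,C\}^2$ are coprime, and at least half of these have $u\le v$.
\end{proof}

The next two observations are Behrend's argument \cite{Beh46}, in the form that we need.

\begin{observation}\label{obv:popular}
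For all integers $q,\ell\ge1$ there is a value $R$ such that at least a $\frac{1}{\ell q^2}$ fraction of the pairs $(x,y)\in[q]_0^\ell\times[q]_0^\ell$ satisfy $\norm{y-x}^2=R$.
\end{observation}

\begin{proof}
The squared distance takes at most $\ell(q-1)^2+1\le\ell q^2$ values.
\end{proof}

\begin{observation}\label{obv:sphere}
Let $x,x',y,y'\in\mathbb R^\ell$ satisfy $\norm{y-x}=\norm{y'-x}=\norm{y-x'}$. If $x+y'=x'+y$, then $x'=x$ and $y'=y$.
\end{observation}

\begin{proof}
Let $z=y'-y=x'-x$. Then $y'-x=(y-x)+z$ and $y-x'=(y-x)-z$. Adding the squared norms of these two vectors gives $2\norm{y-x}^2=2\norm{y-x}^2+2\norm z^2$, so $z=0$.
\end{proof}

\section{Overview}\label{sec:overview}

In both of our constructions, nearly $\sigma^2$ pairs of terminals are joined by unique, edge-disjoint shortest paths with about $L$ edges each. The challenge is to fit these paths into layers with only slightly more than $\sigma$ vertices.

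With weights, this can be done in the plane. We draw all segments between two columns of points, and place vertices only at $x$-coordinates with small denominators. Euclidean weights make each segment a unique shortest path.

Without weights, every forward path is a shortest path. The standard remedy is to add a coordinate that grows by $\norm e^2$ whenever a path moves by a vector $e$. This makes a straight path the only forward path between its endpoints in $V_0$ and $V_L$. A terminal, however, is adjacent to the endpoints of many paths. A forward path from $s$ to $t$ may therefore start on the path of a demand $(s,t')$ and finish on the path of a demand $(s',t)$. Bodwin \cite{Bod21} prevents this by splitting the inner layers into disjoint parts, each carrying at most one path per terminal. A part then carries at most $\sigma$ paths, which limits its average degree to about $\sqrt\sigma$. This forces about $\sigma^{3/2}$ vertices, and is the source of the $n^{2/3}$ barrier.

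We instead write each terminal as a sequence of digits, and treat one digit per level. The \emph{sum} $s_i+t_i$ is the pivot of level $i$, which is where the path starts on that level. The \emph{difference} $t_i-s_i$ is the direction in which the path moves on level $i+1$. Two facts now feed each other.
\begin{itemize}
\item If $(s,t')$ and $(s',t)$ have the same direction on level $i$, then they have the same pivot on level $i$. The reason is that the extra coordinate of this level records any deviation from that direction.
\item If they have the same pivot on level $i$, then their $i^{\text{th}}$ digits agree, by Observation~\ref{obv:sphere}. Hence they have the same direction on level $i+1$.
\end{itemize}
All directions on level $1$ are zero, so the induction starts, and it ends with $t'=t$ and $s'=s$.

The saving comes from where the information is kept. A demand is described by about $2\log\sigma$ bits. About half of them select a vertex in a layer, and the other half select an edge that leaves it. A layer therefore needs only slightly more than $\sigma$ vertices.

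\section{Warm-up: a weighted lower bound of \texorpdfstring{$\Omega(n^{2/3}\sigma^{4/3})$}{Omega(n\textasciicircum(2/3) sigma\textasciicircum(4/3))}}\label{sec:weighted}

We start with Construction~\ref{con:weighted}, which shows how the Farey sequence keeps the layers small. Up to duality, it is the classical grid example for the Szemer\'edi--Trotter theorem \cite{ST83}. Coppersmith and Elkin \cite{CE06} used such configurations for pairwise preservers. The only additional point here is that the lines can be taken to join two small sets of terminals in all possible ways.

\begin{algorithm}[H]
\caption{Weighted$(\mu,C)$}\label{con:weighted}
\textbf{Input:} Integers $\mu,C\ge1$.

\textbf{Output:} A weighted graph $G$ and a set $S$ of $2\mu$ terminals.

\medskip

Let $\tau_0<\cdots<\tau_L$ be the Farey sequence of order $C$

\For{$s,t\in[\mu]_0$}{
Add the path $\pi(s,t)$ through the points $\big(\tau_j,\ s+\tau_j(t-s)\big)\in\mathbb R^2$, for $j=0,\ldots,L$
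}

Let the weight of each edge be its Euclidean length

\Return $G$ and $S=\{0,1\}\times[\mu]_0$
\end{algorithm}

The vertices of $G$ are the points that appear on the paths. Equal points are the same vertex.

\begin{lemma}\label{lem:weighted}
Each $\pi(s,t)$ is the unique shortest path between $(0,s)$ and $(1,t)$, and these paths are edge-disjoint.
\end{lemma}

\begin{proof}
An edge determines the line that contains it, and this line determines $s$ and $t$. Hence the paths are edge-disjoint. The weight of $\pi(s,t)$ is the Euclidean distance between its endpoints. Any path of at most this weight between them must stay on the segment that joins them. It can therefore use only edges of $\pi(s,t)$.
\end{proof}

\begin{theorem}\label{thm:weighted}
$W(n,\sigma)\ge\frac1{144}\,n^{2/3}\sigma^{4/3}$ for all $2\le\sigma\le n$.
\end{theorem}

\begin{proof}
Take $\mu=\lfloor\sigma/2\rfloor\ge\sigma/3$ and $C=\lfloor(n/\sigma)^{1/3}\rfloor\ge\frac12(n/\sigma)^{1/3}$. Suppose that $\tau_j$ has denominator $v\le C$. The second coordinate of a vertex above $\tau_j$ is then a multiple of $1/v$ in $[0,\mu-1]$, so there are at most $C\mu$ such vertices. By Observation~\ref{obv:farey}, the graph has at most $2C^2\cdot C\mu\le C^3\sigma\le n$ vertices. By Lemma~\ref{lem:weighted}, an SDP has at least
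\[
L\mu^2\ \ge\ \frac{C^2\sigma^2}{36}\ \ge\ \frac{\sigma^2(n/\sigma)^{2/3}}{144}
\]
edges.
\end{proof}

Since also $W(n,\sigma)\le n\sigma$, we have $W(n,\sigma)=O(\sigma^2)$ exactly when $\sigma=\Omega(n)$.

\section{An unweighted lower bound of \texorpdfstring{$\sigma^{2+\Omega(c^3)}$}{sigma\textasciicircum(2+Omega(c\textasciicircum3))}}\label{sec:main}

This section presents Construction~\ref{con:main}, which needs no weights. It has the following positive integer parameters, which we fix after proving that the graph is rigid:
\begin{itemize}
\item $k$, where $k+1$ is the number of levels;
\item $q$ and $\ell$, the range and the dimension of a digit;
\item $r$ and $h$, the range and the dimension of a pivot, where $h$ is even and $r^h\ge(2q)^\ell$;
\item $C$, the order of the Farey sequence $\tau_0<\cdots<\tau_L$.
\end{itemize}

\paragraph{Terminals and demands.}
The sets $X$ and $Y$ are two disjoint copies of $\big([q]_0^\ell\big)^k\times[r]_0^{h/2}$. We write a terminal as $s=(s_1,\ldots,s_k,s_{k+1})$ and call $s_i$ its $i^{\text{th}}$ \emph{digit}. With $R$ as in Observation~\ref{obv:popular}, the demands are
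\begin{equation}\label{eq:demands}
P=\big\{(s,t)\in X\times Y\ :\ \norm{t_i-s_i}^2=R\text{ for }i=1,\ldots,k\big\}.
\end{equation}

\paragraph{Pivots and directions.}
Two vectors of $[q]_0^\ell$ have fewer than $(2q)^\ell\le r^h$ possible sums, and equally many possible differences. Fix any injection $\enc_+$ from the sums to $[r]_0^h$, and any injection $\enc_-$ from the differences to $[r]_0^h$. A demand $(s,t)$ has a \emph{pivot} $p_i(s,t)\in[r]_0^h$ and a \emph{direction} $a_i(s,t)\in[r]_0^h$ on each level $i=1,\ldots,k+1$:
\begin{equation}\label{eq:pivots}
p_i(s,t)=\begin{cases}\enc_+(s_i+t_i)& i\le k,\\ (s_{k+1},t_{k+1}) & i=k+1,\end{cases}
\qquad
a_i(s,t)=\begin{cases}0& i=1,\\ \enc_-(t_{i-1}-s_{i-1}) & i\ge2.\end{cases}
\end{equation}

\paragraph{Vertices.}
For $p,a\in\mathbb R^h$ and $\tau\in[0,1]$, define the \emph{block}
\[
B(p,a,\tau)=\big(p+\tau a,\ \ 2\ip ap+\tau\norm a^2\big)\ \in\ \mathbb R^h\times\mathbb R .
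\]
Its first part is the \emph{position} and its last coordinate is the \emph{charge}. A vertex of $V_j$ is a list of $k+1$ blocks, one per level, so every level has a charge of its own. The vertex of the demand $(s,t)$ in $V_j$ is
\begin{equation}\label{eq:vertex}
v_j(s,t)=\Big(B\big(p_i(s,t),a_i(s,t),\tau_j\big)\Big)_{i=1}^{k+1}.
\end{equation}
Equal lists in the same layer are the same vertex. Different layers are disjoint.

\begin{algorithm}[H]
\caption{Unweighted$(k,q,\ell,r,h,C)$}\label{con:main}
\textbf{Input:} Positive integers $k,q,\ell,r,h,C$, with $h$ even and $r^h\ge(2q)^\ell$.

\textbf{Output:} A layered graph $G$ that is rigid for a set $P$ of demands.

\medskip

Let $\tau_0<\cdots<\tau_L$ be the Farey sequence of order $C$

Create the terminals $X$ and $Y$, and define $P$ by \eqref{eq:demands}

\For{$(s,t)\in P$}{
Compute $p_i(s,t)$ and $a_i(s,t)$ for $i=1,\ldots,k+1$ by \eqref{eq:pivots}

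\For{$j=0,\ldots,L$}{
Add the vertex $v_j(s,t)$ of \eqref{eq:vertex} to $V_j$, unless it is already there
}

Add the edges of the path $\pi(s,t)=\big(s,\,v_0(s,t),\ldots,v_L(s,t),\,t\big)$
}

\Return $G$ and $P$
\end{algorithm}

We first prove that $G$ is rigid for $P$, and then bound its size. The easier half of rigidity is edge-disjointness.

\begin{lemma}\label{lem:disjoint}
Every inner edge lies on exactly one path $\pi(s,t)$.
\end{lemma}

\begin{proof}
Consider the edge between $v_{j-1}(s,t)$ and $v_j(s,t)$. On level $i$, the positions of its endpoints differ by $(\tau_j-\tau_{j-1})\,a_i(s,t)$. The edge therefore determines all the directions. Subtracting $\tau_ja_i(s,t)$ from the position in $V_j$, it determines all the pivots too. For $i\le k$, the pivot $p_i$ and the direction $a_{i+1}$ give $s_i+t_i$ and $t_i-s_i$, hence $s_i$ and $t_i$. The pivot $p_{k+1}$ gives $s_{k+1}$ and $t_{k+1}$.
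\end{proof}

For the other half, fix a demand $(s,t)$ and an arbitrary forward path $Q=(s,u_0,\ldots,u_L,t)$. By the definition of the edges at $s$ and at $t$, there are demands $(s,t')$ and $(s',t)$ with
\[
u_0=v_0(s,t')\qquad\text{and}\qquad u_L=v_L(s',t).
\]
Fix such $t'$ and $s'$. For each level $i$, we use the following notation:
\begin{itemize}
\item $(x_{i,j},z_{i,j})$ is the block of $u_j$ on level $i$, for $0\le j\le L$;
\item $e_{i,j}$ is the level-$i$ direction of the demand whose path contains the edge $(u_{j-1},u_j)$, for $1\le j\le L$.
\end{itemize}
The edges of $Q$ may come from many different demands. Nevertheless, by the definition of a block, each of them satisfies
\begin{equation}\label{eq:step}
x_{i,j}-x_{i,j-1}=(\tau_j-\tau_{j-1})\,e_{i,j},
\qquad
z_{i,j}-z_{i,j-1}=(\tau_j-\tau_{j-1})\,\norm{e_{i,j}}^2 .
\end{equation}
The next lemma handles a single level, using only the charge of that level.

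\begin{lemma}\label{lem:level}
Let $1\le i\le k+1$, and suppose that $a_i(s,t')=a_i(s',t)=a$. Then $e_{i,j}=a$ for all $j$, and $p_i(s,t')=p_i(s',t)$.
\end{lemma}

\begin{proof}
Define the \emph{error} of $u_j$ on level $i$ as
\[
\Delta_j=z_{i,j}-2\ip{a}{x_{i,j}}+\tau_j\norm a^2 .
\]
If the block of $u_j$ is $B(p,a,\tau_j)$ for some $p$, then
\[
\Delta_j=\big(2\ip ap+\tau_j\norm a^2\big)-2\ip{a}{p+\tau_ja}+\tau_j\norm a^2=0,
\]
whatever $p$ is. By the assumption of the lemma, this applies to both $u_0$ and $u_L$. Hence $\Delta_0=\Delta_L=0$. On the other hand, \eqref{eq:step} gives
\[
\Delta_j-\Delta_{j-1}=(\tau_j-\tau_{j-1})\big(\norm{e_{i,j}}^2-2\ip a{e_{i,j}}+\norm a^2\big)=(\tau_j-\tau_{j-1})\,\norm{e_{i,j}-a}^2 .
\]
These increments are non-negative and sum to zero, so $e_{i,j}=a$ for all $j$.

Summing the first equation of \eqref{eq:step} over $j$ now gives $x_{i,L}=x_{i,0}+a$. Since $x_{i,0}=p_i(s,t')$ and $x_{i,L}=p_i(s',t)+a$, the two pivots are equal.
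\end{proof}

We now pass through the levels in order.

\begin{lemma}\label{lem:unique}
$Q=\pi(s,t)$. Consequently, $G$ is rigid for $P$.
\end{lemma}

\begin{proof}
We prove by induction on $i=1,\ldots,k+1$ that
\[
s'_i=s_i,\qquad t'_i=t_i,\qquad\text{and}\qquad e_{i,j}=a_i(s,t)\ \text{ for all }j .
\]
The three demands $(s,t)$, $(s,t')$ and $(s',t)$ have the same direction on level $i$. For $i=1$, all three directions are $0$. For $i\ge2$, the direction depends only on the digits of index $i-1$, and these agree by the induction hypothesis. Lemma~\ref{lem:level} therefore gives $e_{i,j}=a_i(s,t)$ for all $j$, and $p_i(s,t')=p_i(s',t)$. There are two cases.
\begin{itemize}
\item \textbf{Case (a): $i\le k$.} As $\enc_+$ is injective, $s_i+t'_i=s'_i+t_i$. All three pairs belong to $P$, so $\norm{t_i-s_i}^2=\norm{t'_i-s_i}^2=\norm{t_i-s'_i}^2=R$. Observation~\ref{obv:sphere} gives $s'_i=s_i$ and $t'_i=t_i$.
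\item \textbf{Case (b): $i=k+1$.} The equality of the pivots reads $(s_{k+1},t'_{k+1})=(s'_{k+1},t_{k+1})$, as required.
\end{itemize}
This completes the induction. In particular $t'=t$, so $u_0=v_0(s,t)$. By \eqref{eq:step}, every step of $Q$ changes every block exactly as the corresponding step of $\pi(s,t)$ does. Hence $u_j=v_j(s,t)$ for all $j$. Together with Lemma~\ref{lem:disjoint}, this proves rigidity.
\end{proof}

Next we count the demands and the vertices.

\begin{lemma}\label{lem:size}
$|P|\ge|X||Y|/(\ell q^2)^k$, and every layer of $G$ has at most
\[
N=2^{(2h+1)k}\cdot C^{(h+1)k}\cdot r^{h+(h+2)k}
\]
vertices.
\end{lemma}

\begin{proof}
The $k$ conditions in \eqref{eq:demands} involve different digits, so the first bound follows from Observation~\ref{obv:popular}.

Consider $V_j$, and let $v\le C$ be the denominator of $\tau_j$. The block on level $1$ is $(p_1,0)$, which takes at most $r^h$ values. On each of the other $k$ levels:
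\begin{itemize}
\item every coordinate of the position is a multiple of $1/v$ in $[0,2(r-1)]$, so it takes at most $2Cr$ values;
\item the charge is a multiple of $1/v$ in $[0,3h(r-1)^2]$, so it takes at most $3Chr^2$ values.
\end{itemize}
Since $3h\le2^{h+1}$, such a block takes at most $(2Cr)^h\cdot3Chr^2\le2^{2h+1}C^{h+1}r^{h+2}$ values. Thus $|V_j|\le N$. Finally, $|X|=|Y|=q^{\ell k}r^{h/2}\le r^{h(k+1)}\le N$.
\end{proof}

We now choose $q$ and $r$ to fit a given number of terminals. Let
\begin{equation}\label{eq:alphabeta}
\alpha=1+\frac{h+4k}{h(2k+1)}\qquad\text{and}\qquad\beta=(h+1)k+2 .
\end{equation}

\begin{lemma}\label{lem:general}
Let $\sigma\ge2$ and $k,\ell,C\ge1$ be integers, and let $h\ge2$ be even. There is a layered graph with $|X|=|Y|=\lfloor\sigma/2\rfloor$ and at most $2^{7k(h+\ell)}\,C^{\beta}\,\sigma^{\alpha}$ vertices that is rigid for a set $P$ with
\[
L|P|\ \ge\ \frac{C^2\,\sigma^{2-2/\ell}}{36\,(4\ell)^k}.
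\]
\end{lemma}

\begin{proof}
Let $Z=\sigma^{2/(2k+1)}$, $q=\lceil Z^{1/\ell}\rceil$ and $r=\lceil(2q)^{\ell/h}\rceil$. Then $r^h\ge(2q)^\ell$, so Construction~\ref{con:main} applies. Moreover,
\[
q\le2Z^{1/\ell}\qquad\text{and}\qquad r\le2\,(4^\ell Z)^{1/h}.
\]
The graph has $L+3\le4C^2$ layers. Since $1+k+2k/h\le3k$ and $Z^{1+k+2k/h}=\sigma^\alpha$, we have
\[
r^{h+(h+2)k}\ \le\ 2^{h+(h+2)k}\,(4^\ell Z)^{1+k+2k/h}\ \le\ 2^{h+(h+2)k+6k\ell}\,\sigma^\alpha .
\]
By Lemma~\ref{lem:size}, the number of vertices is at most
\[
4C^2N\ \le\ 2^{3hk+3k+h+2+6k\ell}\,C^\beta\sigma^\alpha\ \le\ 2^{7k(h+\ell)}\,C^\beta\sigma^\alpha .
\]

The fraction of $X\times Y$ that lies in $P$ is at least
\[
(\ell q^2)^{-k}\ \ge\ (4\ell)^{-k}Z^{-2k/\ell}\ \ge\ (4\ell)^{-k}\sigma^{-2/\ell}.
\]
Also $|X|=|Y|=q^{\ell k}r^{h/2}\ge q^{\ell(k+1/2)}\ge\sigma$. The graph is rigid by Lemma~\ref{lem:unique}, so we may apply Observation~\ref{obv:restrict} with $\mu=\lfloor\sigma/2\rfloor\ge\sigma/3$. At least $\sigma^{2-2/\ell}/(9(4\ell)^k)$ demands remain. The lemma follows, as $L\ge C^2/4$.
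\end{proof}

It remains to fix the other parameters. This gives our main theorem, which answers Question~\ref{que:main}.

\begin{theorem}\label{thm:main}
Let $k\ge2$ be an integer. If $\sigma\ge2^{600k^5}$ and $n\ge\sigma^{1+2/k}$, then
\[
U(n,\sigma)\ \ge\ \sigma^{2+\frac1{10k^3}} .
\]
In particular, for every $c\in(0,1)$ there is a $\sigma_0$ such that $U(n,\sigma)\ge\sigma^{2+c^3/270}$ whenever $\sigma_0\le\sigma\le n^{1-c}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:general} with
\[
h=4k,\qquad\ell=40k^3,\qquad C=\big\lfloor\sigma^{1/(10k^3)}\big\rfloor .
\]
We bound the three factors in the number of vertices, using $k\ge2$.
\begin{itemize}
\item $7k(h+\ell)=28k^2+280k^4\le300k^4\le\frac{\log\sigma}{2k}$, so $2^{7k(h+\ell)}\le\sigma^{1/(2k)}$.
\item $\beta=4k^2+k+2\le5k^2$, so $C^\beta\le\sigma^{1/(2k)}$.
\item $\alpha=1+\frac2{2k+1}$, so $\sigma^\alpha\le\sigma^{1+1/k}$.
\end{itemize}
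The graph thus has at most $\sigma^{1+2/k}\le n$ vertices, and at most $\sigma$ terminals. We have $C\ge\frac12\sigma^{1/(10k^3)}$. By Observation~\ref{obv:rigid}, every SDP has at least
\[
L|P|\ \ge\ \frac{\sigma^{2+\frac1{5k^3}-\frac1{20k^3}}}{144\,(160k^3)^k}\ =\ \sigma^{2+\frac1{10k^3}}\cdot\frac{\sigma^{1/(20k^3)}}{144\,(160k^3)^k}
\]
edges. The last fraction is at least $1$, because its numerator is at least $2^{30k^2}$ and its denominator is at most $2^{8+8k+3k^2}\le2^{9k^2}$.

For the second statement, take $k=\lceil2/c\rceil\le3/c$ and $\sigma_0=2^{600k^5}$. If $\sigma\le n^{1-c}$, then $n\ge\sigma^{1+c}\ge\sigma^{1+2/k}$. Finally, $\frac1{10k^3}\ge\frac{c^3}{270}$.
\end{proof}

\section{Trade-offs between terminals and size}\label{sec:tradeoffs}

The number of levels in Theorem~\ref{thm:main} may grow with $\sigma$. Taking it as large as possible gives our partial answer to Question~\ref{que:threshold} for unweighted graphs.

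\begin{claim}\label{clm:threshold}
If $\sigma$ is sufficiently large and $\sigma\le n/2^{11(\log n)^{4/5}}$, then $U(n,\sigma)\ge\sigma^2\cdot2^{4(\log\sigma)^{2/5}}$.
\end{claim}

\begin{proof}
Let $x=(\frac{\log\sigma}{600})^{1/5}$, assume that $x\ge2$, and let $k=\lfloor x\rfloor\ge2x/3$. Then $\sigma\ge2^{600k^5}$. Since $3.5<600^{1/5}<3.6$, we have
\[
\frac{2\log\sigma}{k}\le\frac{3\log\sigma}{x}\le11(\log n)^{4/5}
\qquad\text{and}\qquad
\frac{\log\sigma}{10k^3}\ge\frac{\log\sigma}{10x^3}\ge4(\log\sigma)^{2/5}.
\]
The first inequality shows that $n\ge\sigma^{1+2/k}$, so Theorem~\ref{thm:main} applies. The second gives the stated bound.
\end{proof}

When $\sigma$ is a fixed power of $n$, we get better exponents by choosing $k$ and $h$ separately.

\begin{claim}\label{clm:framework}
Fix $k\ge1$ and an even $h\ge2$, and let $\alpha,\beta$ be as in \eqref{eq:alphabeta}. For all $2\le\sigma\le n$,
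\[
U(n,\sigma)\ \ge\ \sigma^2\Big(\frac n{\sigma^\alpha}\Big)^{2/\beta}\cdot2^{-O(\sqrt{\log n})}.
\]
\end{claim}

\begin{proof}
Let $\ell=\lceil\sqrt{\log n}\,\rceil$ and $x=\big(n/(2^{7k(h+\ell)}\sigma^\alpha)\big)^{1/\beta}$. It suffices to prove a lower bound of $\sigma^2x^2\cdot2^{-O(\sqrt{\log n})}$. If $x<1$, a complete bipartite graph on the terminals does so. Otherwise, apply Lemma~\ref{lem:general} with $C=\lfloor x\rfloor\ge x/2$. The graph has at most $n$ vertices, and $36(4\ell)^k\sigma^{2/\ell}=2^{O(\sqrt{\log n})}$. Observation~\ref{obv:rigid} completes the proof.
\end{proof}

Table~\ref{tab:examples} lists some instances of Claim~\ref{clm:framework}.

\begin{table}[H]
\centering\small\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$\sigma$ & $k$ & $h$ & $\alpha$ & $\beta$ & \textbf{Lower bound}\\
\hline\hline
$n^{2/3}$ & $2$ & $12$ & $4/3$ & $28$ & $\sigma^{2+1/84-o(1)}$\\
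\hline
$n^{3/4}$ & $4$ & $16$ & $11/9$ & $70$ & $\sigma^{2+1/315-o(1)}$\\
\hline
$n^{4/5}$ & $5$ & $24$ & $7/6$ & $127$ & $\sigma^{2+1/762-o(1)}$\\
\hline
$n^{9/10}$ & $13$ & $52$ & $29/27$ & $691$ & $\sigma^{2+2/18657-o(1)}$\\
\hline
\end{tabular}
\caption{Explicit lower bounds on $U(n,\sigma)$.}\label{tab:examples}
\end{table}

These bounds settle for which exponents of $\sigma$ the size is superquadratic, but they do not determine $U(n,\sigma)$. For $n=\sigma^{1+\gamma}$ and small $\gamma$, our lower bound is $\sigma^{2+\Omega(\gamma^3)}$, while the upper bound of \cite{BV21} is $O(\sigma^{2+2\gamma/3})$. For comparison, the lower bound of \cite{CE06} for $\sigma^2$ \emph{arbitrary} pairs is $\sigma^{2+\Theta(\gamma^2)}$.

Finally, rigidity carries the lower bound over to three related problems.

\begin{claim}\label{clm:variants}
Let $k\ge2$, $\sigma\ge2^{600k^5}$ and $M=\sigma^{2+1/(10k^3)}$.
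\begin{enumerate}
\item There is an unweighted graph with at most $\sigma^{1+2/k}$ vertices and at most $\sigma$ terminals, in which every subgraph that preserves terminal distances up to an additive $+1$ has at least $M$ edges.
\item There is a directed acyclic graph with at most $\sigma^{1+2/k}$ vertices and at most $\sigma$ terminals, in which every subgraph that preserves reachability between terminals has at least $M$ edges.
\item For every integer $g\ge1$, there is an unweighted graph with at most $g\sigma^{1+2/k}$ vertices and sets $S,T$ with $|S|\le\sigma$ and $|T|\le g\sigma$, in which every subgraph that preserves the distances of $S\times T$ has at least $gM$ edges.
\end{enumerate}
\end{claim}

\begin{proof}
Let $G$ be the rigid graph from the proof of Theorem~\ref{thm:main}, for which $L|P|\ge M$. Item 1 is Observation~\ref{obv:rigid}. For item 2, direct every edge towards $Y$. The directed paths from $X$ to $Y$ are exactly the forward paths, so the path of every demand must be kept.

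For item 3, take $g$ copies of $G$ that share the layer $X$ and are otherwise disjoint. Let $S=X$, and let $T$ be the union of the copies of $Y$. A forward path stays within one copy. The graph is therefore rigid for the union of the $g$ copies of $P$, and Observation~\ref{obv:rigid} applies.
\end{proof}

The additive error in item 1 cannot be raised to $+2$ when $k\ge4$. In that case $\sigma\ge n^{2/3}$, and the subset $+2$ spanners of \cite{Pet09,CGK13} have $O(n\sqrt\sigma)=O(\sigma^2)$ edges.

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}
\small

\bibitem{AB17}
A.~Abboud and G.~Bodwin. The 4/3 additive spanner exponent is tight. \emph{Journal of the ACM} 64(4), 2017.

\bibitem{AB24}
A.~Abboud and G.~Bodwin. Reachability preservers: New extremal bounds and approximation algorithms. \emph{SIAM Journal on Computing} 53(2), 2024.

\bibitem{Alo02}
N.~Alon. Testing subgraphs in large graphs. \emph{Random Structures \& Algorithms} 21, 2002.

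\bibitem{Beh46}
F.~A.~Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proceedings of the National Academy of Sciences} 32, 1946.

\bibitem{Bod21}
G.~Bodwin. New results on linear size distance preservers. \emph{SIAM Journal on Computing} 50(2), 2021. Preliminary version in SODA 2017. arXiv:1605.01106.

\bibitem{BHVWX24}
G.~Bodwin, G.~Hoppenworth, V.~Vassilevska Williams, N.~Wein and Z.~Xu. Additive spanner lower bounds with optimal inner graph structure. arXiv:2404.18337, 2024.

\bibitem{BV21}
G.~Bodwin and V.~Vassilevska Williams. Better distance preservers and additive spanners. \emph{ACM Transactions on Algorithms} 17(4), 2021. arXiv:1505.05599.

\bibitem{CCTY26}
Yanyu Chen, Yu Chen, Z.~Tan and M.~Yang. Improved bounds on distance preservers. arXiv:2611.05878, 2026.

\bibitem{CE06}
D.~Coppersmith and M.~Elkin. Sparse sourcewise and pairwise distance preservers. \emph{SIAM Journal on Discrete Mathematics} 20(2), 2006. Preliminary version in SODA 2005.

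\bibitem{CGK13}
M.~Cygan, F.~Grandoni and T.~Kavitha. On pairwise spanners. In \emph{STACS}, 2013.

\bibitem{Hes03}
W.~Hesse. Directed graphs requiring large numbers of shortcuts. In \emph{SODA}, 2003.

\bibitem{Pet09}
S.~Pettie. Low distortion spanners. \emph{ACM Transactions on Algorithms} 6(1), 2009.

\bibitem{RS25}
L.~Roditty and A.~Sapir. Additive, near-additive, and multiplicative approximations for APSP in weighted undirected graphs: Trade-offs and algorithms. arXiv preprint, September 2025.

\bibitem{RS78}
I.~Z.~Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. In \emph{Combinatorics (Keszthely, 1976)}, Colloq.\ Math.\ Soc.\ J\'anos Bolyai 18, 1978.

\bibitem{SSV26}
K.~Simonov, F.~Soheil and S.~Verma. Finding minimum distance preservers: A parameterized study. arXiv:2603.21442, 2026.

\bibitem{ST83}
E.~Szemer\'edi and W.~T.~Trotter. Extremal problems in discrete geometry. \emph{Combinatorica} 3, 1983.

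\end{thebibliography}

\end{document}
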